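\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[toc,page]{appendix}

\newcommand{\lf}{\operatorname{left}}
\newcommand{\rt}{\operatorname{right}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title{An Approximation Scheme for Packing Vertex-Disjoint Cycles in Directed Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of finding as many vertex-disjoint directed cycles as possible in a directed planar graph. The arc-disjoint version can be solved in polynomial time through the Lucchesi--Younger theorem, but the vertex-disjoint version is NP-hard. We give a polynomial-time approximation scheme for it. For every $\varepsilon\in(0,1)$, our deterministic algorithm finds at least $1-\varepsilon$ times the maximum number of cycles in $n^{O(\varepsilon^{-12})}$ time, where $n$ is the number of vertices. The algorithm builds on an idea that Wang used for maximum flows: vertex capacities in a planar graph cause trouble only at saddles, and an acyclic graph with few terminals has few saddles. Earlier algorithms achieved constant approximation ratios, and to our knowledge no ratio below $2$ was known.
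\end{abstract}

\section{Introduction}
Packing disjoint cycles is a basic problem in combinatorial optimization and the packing counterpart of the feedback set problem. In general directed graphs it has no constant-factor approximation unless NP has quasi-polynomial algorithms~\cite{KNSVY07}. Planar graphs behave much better. By the theorem of Lucchesi and Younger~\cite{LY78} and its algorithmic versions~\cite{F81}, a largest family of {\em arc-disjoint} cycles in a directed planar graph can be found in polynomial time.

Here we require the cycles to be {\em vertex-disjoint}, which amounts to giving every vertex capacity one. The usual way to remove a vertex capacity is to stretch the vertex into an arc. This destroys the embedding at a {\em saddle}, a vertex around which four arcs appear in the order in, out, in, out. No other reduction can be expected to work, because the vertex-disjoint problem is NP-hard in planar graphs (Appendix~\ref{A:hard}).

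Earlier work on the planar problem has produced constant factors. Reed and Shepherd~\cite{RS96} showed that integral and fractional packings are within a constant factor of each other, and Cames van Batenburg, Esperet, and M\"uller~\cite{CEM17} improved the constant. The closest work to ours is by Schlomberg, Thiele, and Vygen~\cite{STV23}, whose results include a $(3+\varepsilon)$-approximation that applies to directed cycles and more generally to uncrossable families of cycles. We know of no ratio below $2$ for directed cycles. In undirected planar graphs, an approximation scheme follows from bidimensionality~\cite{FLRS11}. That method needs large treewidth to force many disjoint cycles, which fails for an acyclically oriented grid. To our knowledge, it has remained open whether the directed problem has an approximation scheme. We show that it does.

\begin{theorem}\label{T:main}
Let $G$ be a directed planar graph with $n$ vertices, and let $\nu$ be the maximum number of vertex-disjoint directed cycles in $G$. For every $\varepsilon\in(0,1)$, we can deterministically find at least $(1-\varepsilon)\nu$ vertex-disjoint directed cycles in $n^{O(\varepsilon^{-12})}$ time.
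\end{theorem}

Our starting point is Wang's algorithm for planar maximum flow with vertex capacities~\cite{W18}. Wang observed that a planar relaxation of that problem~\cite{KN94,KN11} can violate vertex capacities only at saddles, and used a lemma of Guattery and Miller~\cite{GM92} to bound the number of saddles by the number of terminals. Lokshtanov, Saurabh, and Xue~\cite{LSX26} recently combined a similar count with the Lucchesi--Younger theorem to get single-exponential parameterized algorithms for planar directed feedback vertex set. In our setting the terminals come from a feedback vertex set of size $O(\nu)$. The count then shows that only $O(\nu)$ arcs of an optimal solution, which we call {\em marked}, are out of reach of the Lucchesi--Younger algorithm. We use this in a local search. Each step guesses a constant number of marked arcs and recomputes everything else exactly, so one step may change every cycle of the solution.

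Local search in planar settings is usually analyzed by applying separators to the graph of conflicts between the current solution and an optimal one~\cite{CH12,MR10,HQ17}. For us that graph can be complete bipartite, since two families of nested cycles can cross. We therefore describe both solutions by face potentials, as in the theory of planar flows~\cite{KNK93}, and slice the difference of the potentials into slabs of constant thickness. Each slab defines a hybrid of the two solutions that violates vertex capacities only at saddles on the border of the slab. Shifting the slabs in the manner of Baker~\cite{B94} makes these violations rare. One cycle may take part in many hybrids, but we show that the conflict graphs of all hybrids have total size linear in $\nu$ once long nested sequences are compressed. Separators can then be applied to these graphs.

Section~\ref{S:prelim} fixes notation and states the results that we use as subroutines. Section~\ref{S:saddles} bounds the number of marked arcs. Section~\ref{S:free} treats graphs without saddles. Section~\ref{S:general} gives the algorithm and proves Theorem~\ref{T:main}.

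\section{Preliminaries}\label{S:prelim}
Throughout, $G$ is a directed graph with $n$ vertices, drawn in the plane with polygonal arcs. Subdividing arcs does not change the problem, so we assume that $G$ is simple and has $O(n)$ arcs. We add a point at infinity to the plane and work on the sphere. All paths and cycles are directed, and all cycles are simple. The {\em inside} of a cycle is the side that avoids the point at infinity. Two cycles {\em meet} if they share a vertex.

{\bf Packings.}
A {\em packing} is a set of cycles no two of which meet. We write $\nu$ for the maximum size of a packing in $G$, and $E(L)$ for the set of arcs of a packing $L$.

{\bf Regions.}
A packing of $p$ cycles cuts the sphere into $p+1$ connected open sets, called its {\em regions}. With the regions as nodes and the cycles as edges, we get a tree. The {\em degree} of a region is the number of cycles that bound it, so a region of degree two is an annulus. A {\em child} of $C\in L$ is a cycle of $L$ that lies inside $C$ and bounds a common region with $C$.

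{\bf Tight packings.}
A packing $L$ in $G$ is {\em tight} if, for every $C\in L$, the only cycle of $G$ that lies in the closed inside of $C$ and meets no cycle of $L\setminus\{C\}$ is $C$ itself. Any packing can be made tight in polynomial time without changing its size. To look for a violating cycle $C'$, delete one arc of $C$ at a time and test the allowed subgraph for cycles. Replacing $C$ by $C'$ lowers the sum, over the cycles of $L$, of the number of enclosed faces, so there are $O(n^2)$ replacements.

{\bf Divisions.}
A {\em string graph} is the intersection graph of finitely many curves in the plane, or equivalently of finitely many connected polygonal sets. Lee~\cite{L17} proved that every string graph with $N$ vertices and $m$ edges has a set of $O(\sqrt m)$ vertices whose removal leaves components of at most $2N/3$ vertices each. Frederickson's recursion~\cite{F87} turns this into the next lemma, which is proved in Appendix~\ref{A:division}.

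\begin{lemma}\label{L:division}
There is an absolute integer constant $\gamma$ with the following property. Let $t\ge1$, and let $I$ be a string graph on $N$ vertices in which any $N'$ vertices span at most $tN'$ edges. Then there are sets $V_1,\dots,V_p$ of at most $\gamma t^3$ vertices each, such that every vertex and every edge of $I$ is contained in some $V_i$ and $\sum_i|V_i|\le N+N/t$.
\end{lemma}

{\bf Subroutines.}
We need two algorithms for directed planar graphs. The first finds a maximum family of arc-disjoint cycles in polynomial time. This is the planar dual of packing directed cuts~\cite{LY78,F81}.

The second finds a small {\em feedback vertex set}, that is, a set of vertices that intersects every cycle. Every directed planar graph has such a set of size at most $12\nu$~\cite{STV23}, and the algorithm of Goemans and Williamson~\cite{GW98} approximates the minimum within a factor of $3$ in polynomial time. We use it to fix a feedback vertex set $X$ of $G$ with
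\[
|X|\le36\nu.
\]

\section{Saddles and marked arcs}\label{S:saddles}
Go once around a vertex $v$ of a directed plane graph, and let $\alpha(v)$ count the corners that lie between an incoming arc and an outgoing arc. This number is even. The vertex is a {\em saddle} if $\alpha(v)\ge4$. Deleting arcs never creates a saddle.

The following lemma of Guattery and Miller~\cite{GM92} is the basis of Wang's algorithms~\cite{W18}. Appendix~\ref{A:saddles} recalls its proof.

\begin{lemma}\label{L:few}
If a directed acyclic plane graph has $k$ non-isolated vertices that are sources or sinks, then it has at most $k$ saddles.
\end{lemma}

For a set $F$ of arcs, we define two subgraphs of $G$.
\begin{itemize}
\item To get $G_F$, delete from $G$ every arc outside $F$ that has an endpoint in $X$. Then delete every arc that no longer lies on a cycle.
\item To get $G'_F$, delete from $G_F$ every arc outside $F$ that has an endpoint at a saddle of $G_F$.
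\end{itemize}
If $F\subseteq F^*$, then $G_F\subseteq G_{F^*}$. Call $F$ {\em unbranched} if no two of its arcs have the same head or the same tail. In that case $G'_F$ has no saddles, because every saddle of $G_F$ is left with at most two arcs.

Let $L$ be any packing in $G$, let $L^*$ be a maximum packing, and let $F^*=E(L)\cup E(L^*)$. Let $W$ consist of $X$ and the saddles of $G_{F^*}$. An arc is {\em marked} if it belongs to $E(L^*)\setminus E(L)$ and has an endpoint in $W$. These objects are used only in the analysis.

\begin{lemma}\label{L:marked}
We have $|W|\le180\nu$, and at most $360\nu$ arcs are marked.
\end{lemma}
\begin{proof}
Each $x\in X$ has at most four arcs in $G_{F^*}$. Replace $x$ by one vertex of degree one for each of these arcs. The resulting graph is plane and acyclic. Every arc of $G_{F^*}$ lies on a cycle, so the new vertices are the only non-isolated sources and sinks. By Lemma~\ref{L:few}, $G_{F^*}$ has at most $4|X|$ saddles outside $X$. Hence $|W|\le5|X|$. Each vertex is incident to at most two arcs of $L^*$, which gives the second bound.
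\end{proof}

\begin{lemma}\label{L:reach}
Let $M$ be a packing in $G$ with $E(M)\subseteq F^*$ that uses at most $r$ marked arcs. Then $M$ is a packing in $G'_F$ for some unbranched set $F$ with $|F\mathbin{\triangle}E(L)|\le3r$.
\end{lemma}
\begin{proof}
Start with $E(L)$. Add each marked arc $e$ of $M$, and remove the arcs of $L$ that have the same head or the same tail as $e$. The resulting set $F\subseteq F^*$ is unbranched and differs from $E(L)$ in at most $3r$ arcs. No arc of $M$ is removed, since $E(M)$ is unbranched. Thus $F$ contains every arc of $M$ with an endpoint in $W$. As $X\subseteq W$, the packing $M$ survives in $G_F$. All saddles of $G_F$ are in $W$ because $G_F\subseteq G_{F^*}$, so $M$ also survives in $G'_F$.
\end{proof}

\section{The saddle-free case}\label{S:free}
Without saddles, the problem reduces to its arc-disjoint version. The corresponding reduction for feedback vertex sets appears in~\cite{LSX26}.

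\begin{lemma}\label{L:exact}
A maximum packing in a directed plane graph without saddles can be found in polynomial time.
\end{lemma}
\begin{proof}
The incoming arcs of each vertex $v$ are consecutive around $v$. We can therefore replace $v$ by an arc $(v^{in},v^{out})$, attaching the incoming arcs to $v^{in}$ and the outgoing arcs to $v^{out}$, and keep the graph planar. Packings correspond to families of arc-disjoint cycles in the new graph.
\end{proof}

We also need to combine packings. In the rest of this section, $H$ is a directed plane graph without saddles in which every vertex has an incoming arc and an outgoing arc. It need not be connected.

Let $\lf(e)$ and $\rt(e)$ be the faces on the two sides of an arc $e$. Picture a vertex $v$ with its incoming arcs below it and its outgoing arcs above it, and let $\lf(v)$ and $\rt(v)$ be the faces on its left and right. Going from $\rt(v)$ to $\lf(v)$ around $v$, in either direction, we cross arcs only from right to left.

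A set $S$ of faces is {\em closed} if $\rt(e)\in S$ implies $\lf(e)\in S$ for every arc $e$. Let $\partial S$ be the set of arcs with exactly one side in $S$. If $S$ is closed, $\lf(v)\in S$, and $\rt(v)\notin S$, then $\partial S$ has exactly one arc entering $v$ and one arc leaving $v$. At all other vertices it has no arcs. So the boundary of a closed set is a packing, and we let $\beta(S)$ be its number of cycles.

A {\em potential} is an integer function $\pi$ on the faces of $H$ such that
\[
\pi(\lf(e))\ge\pi(\rt(e))\ \text{ for all arcs } e,\qquad
\pi(\lf(v))\le\pi(\rt(v))+1\ \text{ for all vertices } v.
\]
The values of $\pi$ around a vertex differ by at most one. The sets $\{\pi\ge i\}$ are closed, and their boundaries are vertex-disjoint for different integers $i$. Together these boundaries form a packing $P(\pi)$, whose arcs are exactly those across which $\pi$ changes. The cycles of $\partial\{\pi\ge i\}$ have {\em level} $i$. Thus the level of a cycle equals $\pi(\lf(v))$ for each of its vertices $v$.

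Every packing in $H$ has the form $P(\pi)$: let $\pi(\phi)$ count the cycles that have the face $\phi$ on their left side. Adding a constant to a potential gives a potential, and so does taking the pointwise minimum $\pi\wedge\sigma$ or maximum $\pi\vee\sigma$ of two potentials. The next lemma is a form of the familiar uncrossing argument for directed cuts.

\begin{lemma}\label{L:uncross}
For any potentials $\pi$ and $\sigma$, we have $|P(\pi\wedge\sigma)|+|P(\pi\vee\sigma)|\ge|P(\pi)|+|P(\sigma)|$.
\end{lemma}
\begin{proof}
The {\em components} of a set $S$ of faces are those of the subgraph that it induces in the undirected dual graph. Let $\kappa(S)$ be their number. For closed $S$, the regions of $\partial S$ correspond to the components of $S$ and of its complement $\overline S$. Hence
\[
\beta(S)=\kappa(S)+\kappa(\overline S)-1.
\]
Let $S$ and $T$ be closed. Form a bipartite multigraph whose nodes are the components of $S$ and of $T$. For each component of $S\cap T$, add an edge between the two nodes that contain it. Since both sets are closed, no arc has one side in $S\setminus T$ and the other in $T\setminus S$. The multigraph therefore has $\kappa(S\cup T)$ components, and so
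\[
\kappa(S\cup T)\ge\kappa(S)+\kappa(T)-\kappa(S\cap T).
\]
The same argument applies to $\overline S$ and $\overline T$. It follows that $\beta(S\cap T)+\beta(S\cup T)\ge\beta(S)+\beta(T)$. Now take $S=\{\pi\ge i\}$ and $T=\{\sigma\ge i\}$, and sum over $i$.
\end{proof}

The minimum and the maximum also control how many cycles of equal level can meet.

\begin{lemma}\label{L:pairs}
Let $\pi$ and $\sigma$ be potentials, and let $A\subseteq P(\pi)$. Suppose that each of $P(\pi\wedge\sigma)$ and $P(\pi\vee\sigma)$ has at most $q$ cycles that meet a cycle of $A$. Then there are at most $4q$ pairs $(C,D)\in A\times P(\sigma)$ such that $C$ and $D$ meet and have the same level.
\end{lemma}
\begin{proof}
Fix a level $i$, and let $S=\{\pi\ge i\}$ and $T=\{\sigma\ge i\}$. For each pair $(C,D)$ of this level, choose a common vertex $v$. Then $\lf(v)$ lies in a component $U$ of $S\cap T$, and $\rt(v)$ lies in a component $U'$ of $\overline{S\cup T}$. Join $U$ to $U'$ by an edge.

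The components $U$ and $U'$ determine the regions of $\partial S$ on both sides of $C$, and hence they determine $C$. They determine $D$ in the same way. So the edges that we added form a simple bipartite graph. This graph is planar, because its nodes correspond to disjoint connected open sets and each edge can be drawn through its own vertex $v$. The number of pairs of level $i$ is thus at most twice the number of nodes used.

Each node $U$ is the region on the left of a cycle of $\partial(S\cap T)$ through a chosen vertex $v$. Each node $U'$ is the region on the right of such a cycle of $\partial(S\cup T)$. These are cycles of level $i$ in $P(\pi\wedge\sigma)$ and $P(\pi\vee\sigma)$ that meet a cycle of $A$. Over all levels, at most $2q$ nodes are used.
\end{proof}

\section{The general case}\label{S:general}
Let $h\ge1$ be an integer, which we will choose to be $\Theta(1/\varepsilon)$, and let $r=\gamma h^{12}$. The algorithm is the following local search.
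\begin{itemize}
\item Compute $X$, and set $L=\emptyset$.
\item Repeat:
\begin{enumerate}
\item Make $L$ tight.
\item For every unbranched set $F$ with $|F\mathbin{\triangle}E(L)|\le3r$, find a maximum packing in $G'_F$ using Lemma~\ref{L:exact}.
\item If one of these packings is larger than $L$, let it be the new $L$. Otherwise return $L$.
\end{enumerate}
\end{itemize}
There are at most $n+1$ rounds, and each round examines $n^{O(r)}$ sets. The running time is therefore $n^{O(h^{12})}$. From now on, $L$ is the packing returned, and $L^*$, $W$, and the marked arcs are as in Section~\ref{S:saddles}. We will prove that
\begin{equation}\label{E:goal}
\nu-|L|=O(\nu/h).
\end{equation}
All hidden constants are absolute, so Theorem~\ref{T:main} follows.

We first remove the saddles from the union of $L$ and $L^*$. Such a saddle $v$ has exactly four arcs. They alternate in direction, so the two arcs of $L^*$ are consecutive around $v$. Pull these two arcs slightly away from $v$ and attach them to a new vertex $v^*$. We call $v$ a {\em split vertex}. Doing this at every saddle of the union gives a plane graph $H$ to which Section~\ref{S:free} applies, and both $L$ and $L^*$ are packings in $H$. For each split vertex $v$, fix a short curve from $v^*$ to $v$ through a face of $H$, called the {\em link} of $v$. The links are pairwise disjoint.

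The union is a subgraph of $G_{F^*}$, so every split vertex $v$ is in $W$, and both arcs at $v^*$ are marked. A packing in $H$ has a {\em collision} at $v$ if it uses both $v$ and $v^*$.

\begin{lemma}\label{L:exchange}
Let $A\subseteq L$, and let $B$ be a packing in $H$ that meets no cycle of $L\setminus A$ and uses at most $r$ marked arcs. Then $|B|-|A|$ is at most the number of collisions of $(L\setminus A)\cup B$. In particular, if $B$ uses no marked arc, then $|B|\le|A|$.
\end{lemma}
\begin{proof}
For each collision $v$ of $(L\setminus A)\cup B$, delete the cycle through $v^*$. What remains is a packing in $G$ that satisfies the hypothesis of Lemma~\ref{L:reach}. Since the algorithm stopped, it has at most $|L|$ cycles. If $B$ uses no marked arc, then no vertex $v^*$ is used and there are no collisions.
\end{proof}

The proof of~\eqref{E:goal} takes place in $H$ and has three stages. Stage 1 distributes the gap $\nu-|L|$ among hybrids of $L$ and $L^*$. Stage 2 bounds the complexity of each hybrid. Stage 3 breaks each hybrid into exchanges to which Lemma~\ref{L:exchange} applies.

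\subsection{Stage 1}
Let $\pi$ and $\pi^*$ be potentials with $P(\pi)=L$ and $P(\pi^*)=L^*$, and let $g=\pi^*-\pi$. When we cross an arc from right to left, $g$ rises by one if the arc is only in $L^*$, falls by one if it is only in $L$, and stays the same if it is in both. An arc has {\em layer} $z$ if the values of $g$ on its two sides are $z-1$ and $z$.

For integers $a\le c$, define the potential
\[
\pi_{a,c}=(\pi+a)\vee\bigl(\pi^*\wedge(\pi+c)\bigr)=\pi+\max\{a,\min\{g,c\}\}
\]
and the {\em hybrid} $M_{a,c}=P(\pi_{a,c})$. The hybrid is obtained from $L$ by removing the arcs of $L$ with layers in $(a,c]$ and adding the arcs of $L^*$ with layers in $(a,c]$. For $a\le b\le c$, we have
\begin{equation}\label{E:split}
\pi_{a,c}\wedge(\pi+b)=\pi_{a,b}\qquad\text{and}\qquad\pi_{a,c}\vee(\pi+b)=\pi_{b,c}.
\end{equation}
If $C\in L$ and $D\in M_{a,c}$ share a vertex $v$, then evaluating $\pi$ and $\pi_{a,c}$ at $\lf(v)$ gives
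\begin{equation}\label{E:levels}
a\le\operatorname{level}(D)-\operatorname{level}(C)\le c.
\end{equation}

Partition the integers into {\em slabs} $(a_j,a_{j+1}]$, where $a_j=a_0+jh$, and let $M_j=M_{a_j,a_{j+1}}$. By~\eqref{E:split} and Lemma~\ref{L:uncross}, we have $|M_{a,c}|+|L|\le|M_{a,b}|+|M_{b,c}|$. Also, $M_{a,c}=L^*$ when $[a,c]$ contains all values of $g$. Induction gives
\begin{equation}\label{E:gap}
\nu-|L|\le\sum_j\bigl(|M_j|-|L|\bigr).
\end{equation}

Let $v$ be a split vertex. The two arcs at $v$ have a common layer, and so do the two arcs at $v^*$. All four arcs border the face that contains the link, so the two layers differ by at most one. Call $v$ {\em cut} if these layers are in different slabs. This happens for at most one $a_0\in\{0,\dots,h-1\}$, so we can choose $a_0$ such that at most $|W|/h$ vertices are cut. Let $x_j$ be the number of cut vertices $v$ for which the arcs at $v^*$ have their layer in slab $j$. Then
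\begin{equation}\label{E:cut}
\sum_jx_j\le180\nu/h.
\end{equation}

For $C\in L$, let $\Lambda(C)$ be the set of values of $g$ on the faces incident to vertices of $C$. This is an interval of integers, since $g$ changes by at most one across an arc. Call $C$ {\em active} in slab $j$ if $\Lambda(C)$ intersects $[a_j,a_{j+1}]$. Let $\ell_j$ be the number of active cycles with no active cycle inside them. Let $m_j$ be the number of marked arcs with layers in slab $j$, and let $w_j=\ell_j+m_j$. The next lemma is the only place where tightness is used.

\begin{lemma}\label{L:weight}
We have $\sum_jw_j=O(\nu)$.
\end{lemma}
\begin{proof}
Lemma~\ref{L:marked} bounds $\sum_jm_j$. Let $C\in L$ have children $C_1,\dots,C_d$. We claim that
\begin{equation}\label{E:fresh}
\Bigl|\Lambda(C)\setminus\bigcup_{i=1}^d\Lambda(C_i)\Bigr|\le6d+5.
\end{equation}
The values of $g$ around any vertex differ by at most two. Call an arc of $H$ a {\em spoke} if it has an endpoint on $C$ and its interior lies inside $C$. If there are no spokes, then all corners on the inner side of $C$ belong to one face, and $|\Lambda(C)|\le5$.

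Otherwise, consider any spoke. It belongs to $L^*$. Follow its cycle of $L^*$ away from $C$, forward or backward as appropriate, until we first reach a vertex that is on $L$ or has the form $v^*$. Call this walk $Q$. In $G$, the walk $Q$ runs inside $C$, has both ends on $L$, and has no inner vertex on $L$. If both ends were on $C$, then $Q$ and a possibly trivial path of $C$ would form a cycle that contradicts tightness. So in $G$ the walk ends on a child $C_i$.

The inner vertices of $Q$ have degree two in $H$, so the faces on the two sides of $Q$ do not change along $Q$. One of these faces is incident to a vertex of $C_i$; if $Q$ ends at $v^*$, it is the face that contains the link. Hence the values of $g$ on both sides of the spoke are within one of $\Lambda(C_i)$. Every corner on the inner side of $C$ belongs to a face that borders a spoke, as we see by walking along $C$ to the next spoke. So every value in $\Lambda(C)$ is within three of one of the $d$ intervals $\Lambda(C_i)$. This proves~\eqref{E:fresh}.

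If $C$ is counted by $\ell_j$, then $[a_j,a_{j+1}]$ contains a value from the set in~\eqref{E:fresh}. Each integer lies in at most two of these intervals, and each cycle is a child of at most one cycle. Therefore $\sum_j\ell_j\le22|L|\le22\nu$.
\end{proof}

\subsection{Stage 2}
Fix a slab $(a,c]=(a_j,a_{j+1}]$, and drop the subscript $j$ from $\ell_j$, $m_j$, and $w_j$. An arc is {\em new} if it belongs to $L^*$ and has its layer in the slab.

A cycle of $L$ that contains an endpoint of an arc with layer in the slab is active. Hence every inactive cycle belongs to $M_{a',c'}$ whenever $a\le a'\le c'\le c$. Removing the inactive cycles from such a hybrid leaves a {\em reduced hybrid}. The cycles of a reduced hybrid meet no inactive cycle, and they consist of new arcs and arcs of active cycles.

In this stage and the next, {\em region} means a region of the packing of active cycles. A region is {\em plain} if it has degree two and contains no marked new arc. A {\em stack} is a maximal sequence $C_1,\dots,C_p$ of distinct active cycles in which each two consecutive cycles bound a plain region. The stacks partition the active cycles. If $p\ge2h+3$, then $C_{h+2},\dots,C_{p-h-1}$ are {\em tube cycles}. Their union with the regions between them is a {\em tube}, whose {\em ends} are $C_{h+2}$ and $C_{p-h-1}$. A tube is thus a closed annulus or a single cycle. The other active cycles are {\em core cycles}.

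\begin{lemma}\label{L:core}
There are at most $2w$ tubes and at most $8hw$ core cycles.
\end{lemma}
\begin{proof}
We may assume that some cycle is active. A region of degree one either contains the point at infinity or is the inside of a cycle counted by $\ell$. So the tree of regions has at most $\ell+1$ leaves. In a tree with $\lambda\ge2$ leaves, the degrees other than two sum to at most $\lambda+3(\lambda-2)$. The degrees of the regions that are not plain therefore sum to at most $4\ell+2m\le4w$. Each stack accounts for two units of this sum, so there are at most $2w$ stacks. A stack has at most one tube and at most $2h+2\le4h$ core cycles.
\end{proof}

We next show that few cycles can enter a tube. Consider a plain region bounded by $C$ and $C'$. A {\em chord} is a path of new arcs through this region, possibly closed, that has both ends on $C\cup C'$ and no inner vertex on $L$. Its inner vertices have degree two, so all of its arcs have the same layer. Every new arc of the region that is incident to $C$ extends to a unique chord: following $L^*$ preserves the layer until we reach a cycle of $L$, and that cycle must be active. A chord with one end on $C$ and the other on $C'$ is a {\em bridge}. The region is {\em opposed} if it is on the left of both $C$ and $C'$ or on the right of both.

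\begin{lemma}\label{L:bridges}
An opposed plain region has at most $4h$ bridges.
\end{lemma}
\begin{proof}
By symmetry, let the region be on the left of both $C$ and $C'$. Suppose that at least five bridges have the same layer $z$. They cut the annulus into as many sectors.

Walk through one sector, close to $C$, from one of its bridges to the other. The truth value of $g\ge z$ changes exactly when we cross an end of a chord of layer $z$. Such a chord is not a bridge, so both of its ends are on $C$ within the sector, and we cross both. The truth value is therefore the same at the start and the finish of the walk. A bridge of layer $z$ has $g\ge z$ on its left and $g<z$ on its right. Hence the sector is on the left of both of its bridges or on the right of both.

These two kinds of sectors alternate around the annulus, so there are at least three of the first kind. Each of them is on the left of all its boundary arcs, so it is bounded by a directed cycle. We claim that these cycles are disjoint. At most two bridges end at any vertex. So two of the cycles can share a vertex $v$ only if one sector of the second kind lies between them and both of its bridges end at $v$. Then each of these three sectors has a corner at $v$ between an incoming arc and an outgoing arc. This makes $v$ a saddle, and $H$ has none.

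We have found three disjoint cycles that use no marked arc and meet no cycle of $L$ except $C$ and $C'$. This contradicts Lemma~\ref{L:exchange}. So each of the $h$ layers has at most four bridges.
\end{proof}

\begin{lemma}\label{L:tube}
A tube cycle meets at most $11h$ cycles of any reduced hybrid.
\end{lemma}
\begin{proof}
Number the stack so that the tube cycle is $C_0$. The stack contains $C_{-h-1},\dots,C_{h+1}$.

Suppose that a cycle $D$ of the reduced hybrid meets both $C_0$ and $C_{h+1}$. Then $D$ contains a bridge in each of the $h+1$ regions between them. In particular, no cycle of $L$ separates $C_i$ from $C_{i+1}$ for $0\le i\le h$. If none of these regions were opposed, then the levels of $C_0,\dots,C_{h+1}$ would rise by one at every step or fall by one at every step. But by~\eqref{E:levels}, the levels of $C_0$ and $C_{h+1}$ differ by at most $h$. So one of the regions is opposed. Every cycle that meets both $C_0$ and $C_{h+1}$ uses a bridge of this region, so by Lemma~\ref{L:bridges} there are at most $4h$ such cycles. Likewise, at most $4h$ cycles meet both $C_0$ and $C_{-h-1}$.

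The remaining cycles that meet $C_0$ lie strictly between $C_{-h-1}$ and $C_{h+1}$. They use no marked arc, and the only cycles of $L$ that they can meet are $C_{-h},\dots,C_h$. By Lemma~\ref{L:exchange}, there are at most $2h+1$ of them. The total is at most $10h+1\le11h$.
\end{proof}

\begin{lemma}\label{L:sparse}
In any reduced hybrid, at most $53hw$ cycles meet a core cycle. Moreover, there are $O(h^2w)$ pairs $(C,D)$ such that $C$ is a core cycle, $D\in M_{a,c}$, and $C$ meets $D$.
\end{lemma}
\begin{proof}
Consider the cycles of a reduced hybrid that meet a core cycle. At most $w$ of them use a marked arc. Those that also meet a tube cycle must meet an end of that tube, so there are at most $2w\cdot2\cdot11h$ of them. The rest use no marked arc and meet only core cycles of $L$. By Lemmas~\ref{L:exchange} and~\ref{L:core}, there are at most $8hw$ of these. This proves the first claim.

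By~\eqref{E:levels}, for each pair $(C,D)$ there is an integer $b\in[a,c]$ such that the level of $C$ under $\pi+b$ equals the level of $D$ under $\pi_{a,c}$. Apply Lemma~\ref{L:pairs} to these two potentials, with $A$ the set of core cycles. By~\eqref{E:split} and the first claim, we may take $q=53hw$, since inactive cycles meet no core cycle. Summing over the $h+1$ values of $b$ proves the second claim.
\end{proof}

\subsection{Stage 3}
We keep the same slab and bound its term in~\eqref{E:gap}.

\begin{lemma}\label{L:slab}
We have $|M_j|-|L|\le x_j+O(w_j/h)$.
\end{lemma}
\begin{proof}
Let $M$ be the reduced hybrid of $M_j$, and let $K$ be the set of active cycles. Then $|M_j|-|L|=|M|-|K|$. A cycle of $M$ is {\em confined} if it is contained in a tube, and {\em free} otherwise. Confined cycles use no marked arc, and the only cycles of $L$ that they meet are tube cycles of their own tube. A free cycle that intersects a tube meets one of its ends. By Lemma~\ref{L:tube}, each tube intersects at most $22h$ free cycles.

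{\bf The conflict graph.}
Suppose that $v$ is a split vertex, that $v$ is not cut, and that $v^*$ lies on a cycle $D\in M$. Then $D$ is free, because it uses marked arcs. The arcs at $v$ have their layer in the slab, so $v$ is not on $M$, and the cycle of $L$ through $v$ is active. This cycle bounds the region that contains $v^*$. That region is not plain, so the cycle is a core cycle. For every such $v$, attach the link of $v$ to $D$.

Let $I$ be the intersection graph of the core cycles, the tubes, and the free cycles with their links. It is a string graph. The core cycles and tubes are pairwise disjoint, and so are the free cycles with their links. Thus every edge of $I$ joins a free cycle to a core cycle or a tube. The links do not touch the tubes.

By Lemma~\ref{L:exchange}, a free cycle that meets no cycle of $L$ uses a marked arc. Every other free cycle meets a core cycle or an end of a tube. There are at most $m$ attached links. By Lemmas~\ref{L:core}, \ref{L:tube}, and~\ref{L:sparse}, the graph $I$ therefore has $O(hw)$ vertices and $O(h^2w)$ edges.

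{\bf The division.}
Let $t=h^3$. Discard every free cycle that has more than $t$ neighbors in $I$ or uses more than $t$ marked arcs. This discards $O(w/h)$ cycles. In the rest of $I$, any $N'$ vertices span at most $tN'$ edges. Apply Lemma~\ref{L:division} to get sets $V_1,\dots,V_p$, each of size at most $\gamma h^9$. If $N$ is the number of remaining vertices, then
\[
s:=\sum_i|V_i|-N\le N/h^3=O(w/h^2).
\]
Call a vertex of $I$ {\em shared} if it lies in more than one $V_i$. At most $s$ vertices are shared. Discard all shared free cycles and all free cycles adjacent to a shared tube. This discards at most $22hs=O(w/h)$ more cycles.

{\bf The exchanges.}
Let $A_i$ consist of the core cycles in $V_i$ and the tube cycles of the unshared tubes in $V_i$. Let $B_i$ consist of the surviving free cycles in $V_i$ and the confined cycles of the unshared tubes in $V_i$. The sets $B_i$ are disjoint subsets of $M$.

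A surviving free cycle in $V_i$ is unshared, so all of its neighbors are in $V_i$. None of them is a shared tube. Hence $B_i$ meets no cycle of $L\setminus A_i$. Also, $B_i$ uses at most $\gamma h^9t=r$ marked arcs, so Lemma~\ref{L:exchange} applies.

Suppose that $(L\setminus A_i)\cup B_i$ has a collision at $v$. Then $v^*$ is on $B_i$. If $v$ were not cut, then $v$ would not be on $B_i$, and the link of $v$ would put the cycle of $L$ through $v$ in $A_i$. This is impossible, so $v$ is one of the vertices counted by $x_j$. Each $v^*$ lies on at most one $B_i$. It follows that
\[
\sum_i|B_i|\le\sum_i|A_i|+x_j.
\]
By Lemma~\ref{L:exchange} again, a shared tube has at most as many confined cycles as tube cycles. Let $y$ be the total number of tube cycles in shared tubes. The sets $A_i$ avoid these cycles and overlap only in shared core cycles, so $\sum_i|A_i|+y\le|K|+s$. Every cycle of $M$ is in some $B_i$, is confined to a shared tube, or was discarded. Therefore
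\[
|M|\le\sum_i|B_i|+y+O(w/h)\le|K|+s+x_j+O(w/h)=|K|+x_j+O(w/h).\qedhere
\]
\end{proof}

Combining~\eqref{E:gap} and~\eqref{E:cut} with Lemmas~\ref{L:weight} and~\ref{L:slab}, we get
\[
\nu-|L|\le\sum_jx_j+O\Bigl(\frac1h\sum_jw_j\Bigr)=O(\nu/h).
\]
This is~\eqref{E:goal}. Taking $h$ to be a sufficiently large constant times $\lceil1/\varepsilon\rceil$ completes the proof of Theorem~\ref{T:main}.

\subsection{Discussion}
The problem is NP-hard and its optimum is an integer between $0$ and $n$, so it has no fully polynomial approximation scheme unless $\mathrm P=\mathrm{NP}$. We do not know whether the running time can be improved to $f(\varepsilon)n^{O(1)}$. Our proof also does not cover larger vertex capacities. The arcs used at a saddle of large capacity can span many layers, so shifting the slabs no longer avoids it. Finally, one can ask for approximation schemes for the other uncrossable families of~\cite{STV23}, such as odd cycles. There the cycles have no given orientation, and it is not clear what should replace the potentials.

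\begin{thebibliography}{99}
\bibitem{B94} B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. {\em J. ACM} 41, 1994.
\bibitem{CEM17} W. Cames van Batenburg, L. Esperet, and T. M\"uller. Coloring Jordan regions and curves. {\em SIAM J. Discrete Math.} 31, 2017.
\bibitem{CH12} T. M. Chan and S. Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. {\em Discrete Comput. Geom.} 48, 2012.
\bibitem{FLRS11} F. V. Fomin, D. Lokshtanov, V. Raman, and S. Saurabh. Bidimensionality and EPTAS. In {\em Proc. SODA}, 2011.
\bibitem{F81} A. Frank. How to make a digraph strongly connected. {\em Combinatorica} 1, 1981.
\bibitem{F87} G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. {\em SIAM J. Comput.} 16, 1987.
\bibitem{GJS76} M. R. Garey, D. S. Johnson, and L. Stockmeyer. Some simplified NP-complete graph problems. {\em Theoret. Comput. Sci.} 1, 1976.
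\bibitem{GW98} M. X. Goemans and D. P. Williamson. Primal-dual approximation algorithms for feedback problems in planar graphs. {\em Combinatorica} 18, 1998.
\bibitem{GM92} S. Guattery and G. L. Miller. A contraction procedure for planar directed graphs. In {\em Proc. SPAA}, 1992.
\bibitem{HQ17} S. Har-Peled and K. Quanrud. Approximation algorithms for polynomial-expansion and low-density graphs. {\em SIAM J. Comput.} 46, 2017.
\bibitem{KN11} H. Kaplan and Y. Nussbaum. Maximum flow in directed planar graphs with vertex capacities. {\em Algorithmica} 61, 2011.
\bibitem{KN94} S. Khuller and J. Naor. Flow in planar graphs with vertex capacities. {\em Algorithmica} 11, 1994.
\bibitem{KNK93} S. Khuller, J. Naor, and P. Klein. The lattice structure of flow in planar graphs. {\em SIAM J. Discrete Math.} 6, 1993.
\bibitem{KNSVY07} M. Krivelevich, Z. Nutov, M. R. Salavatipour, J. Verstra\"ete, and R. Yuster. Approximation algorithms and hardness results for cycle packing problems. {\em ACM Trans. Algorithms} 3, 2007.
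\bibitem{L17} J. R. Lee. Separators in region intersection graphs. In {\em Proc. ITCS}, 2017.
\bibitem{LSX26} D. Lokshtanov, S. Saurabh, and J. Xue. Single-exponential algorithms for directed feedback vertex set on planar digraphs. arXiv:2609.32728, 2026.
\bibitem{LY78} C. L. Lucchesi and D. H. Younger. A minimax theorem for directed graphs. {\em J. London Math. Soc. (2)} 17, 1978.
\bibitem{MR10} N. H. Mustafa and S. Ray. Improved results on geometric hitting set problems. {\em Discrete Comput. Geom.} 44, 2010.
\bibitem{RS96} B. A. Reed and F. B. Shepherd. The Gallai--Younger conjecture for planar graphs. {\em Combinatorica} 16, 1996.
\bibitem{STV23} N. Schlomberg, H. Thiele, and J. Vygen. Packing cycles in planar and bounded-genus graphs. In {\em Proc. SODA}, 2023.
\bibitem{W18} Y. Wang. Maximum integer flows in directed planar graphs with multiple sources and sinks and vertex capacities. arXiv:1804.08683, 2018.
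\end{thebibliography}

\begin{appendices}
\section{Proof of Lemma~\ref{L:division}}\label{A:division}
Apply Lee's theorem to the subgraph induced by a set $V$ of $N'$ vertices, and group the remaining components into two sides. For an absolute integer constant $\mu\ge1$, this gives $V=V'\cup V''$ such that $|V'\cap V''|\le\mu\sqrt{tN'}$, the sets $V'\setminus V''$ and $V''\setminus V'$ each have at most $2N'/3$ vertices, and no edge joins these two sets.

Let $\gamma=256\mu^2$. Starting with the set of all vertices, replace $V$ by $V'$ and $V''$ whenever $N'>\gamma t^3$. Every vertex and every edge stays inside some set. Both new sets have size at most $2N'/3+N'/16\le3N'/4$, and their total size is at most $N'(1+\mu\sqrt{t/N'})$. Along any branch of the recursion, the terms $\mu\sqrt{t/N'}$ sum to at most
\[
\frac1{16t}\sum_{i\ge0}(3/4)^{i/2}\le\frac1{2t}.
\]
By induction on the recursion tree, the final sets have total size at most $N$ times the largest product of the factors $1+\mu\sqrt{t/N'}$ along a branch. This is at most $Ne^{1/(2t)}\le N+N/t$.

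\section{Proof of Lemma~\ref{L:few}}\label{A:saddles}
We follow~\cite{GM92,W18}. It suffices to treat one connected component with $V$ vertices, $E\ge1$ arcs, and $F$ faces. There are $2E$ corners. A corner that is not counted by any $\alpha(v)$ is one where the arcs along the boundary walk of its face change direction. Each face has at least two such corners, because the graph is acyclic. Thus $\sum_v\alpha(v)\le2E-2F$, and Euler's formula gives
\[
\sum_v\bigl(\alpha(v)/2-1\bigr)\le E-F-V=-2.
\]
Sources and sinks contribute $-1$ to this sum, saddles contribute at least $1$, and all other vertices contribute $0$. So the component has fewer saddles than sources and sinks.

\section{NP-hardness}\label{A:hard}
For completeness, we give a reduction from independent set in planar graphs~\cite{GJS76}. We may assume that the minimum degree is at least two. Subdivide every edge twice, which raises the independence number by the number of edges, and call the result $J$.

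Put a node on each edge of $J$. For each vertex $v$ of $J$, join the nodes on its edges by a clockwise cycle $C_v$. The resulting directed graph is planar, and two distinct cycles $C_u$ and $C_v$ meet exactly when $u$ and $v$ are adjacent. Any other directed cycle passes from one $C_u$ to another at distinct nodes, so it traces a closed trail in $J$. This trail uses both edges of some vertex $v$ of degree two. The cycle therefore contains both nodes of $C_v$ and can be replaced by $C_v$ in any packing. Hence the maximum size of a packing equals the independence number of $J$.
\end{appendices}
\end{document}
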